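# On Fermat's Last Theorem over real quadratic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Fermat's Last Theorem for all large prime exponents over every real quadratic field in which 2 is not inert. The proof attaches to a solution a three-dimensional hypergeometric Galois representation which, unlike that of the Frey curve, is residually unramified at 2. Using a reciprocity law, we also remove the Wendt condition from Kraus's theorem over $\mathbb Q(\sqrt5)$. Together with work of Freitas and Kraus, this gives the asymptotic theorem over $\mathbb Q(\sqrt d)$ for every squarefree $d\ge2$ with $d\not\equiv21\pmod{24}$.

## INTRODUCTION

Fermat's Last Theorem (FLT) holds over a number field $K$ for a prime exponent $p$ if $a^p+b^p+c^p=0$ has no solution in $K$ with $abc\ne0$. It holds *asymptotically* if it holds for all large $p$.

Kraus [22] proved FLT over $\mathbb Q(\sqrt5)$ for those $p$ admitting a suitable auxiliary prime $np+1$ that does not divide Wendt's resultant $W_n$, and he settled all $5\le p<10^7$. Chen, Efemwonkieke and Sun [6] treated a set of exponents of density $5/8$. Freitas and Siksek [12] proved asymptotic FLT for five sixths of the real quadratic fields $\mathbb Q(\sqrt d)$. Freitas and Kraus [10] raised this proportion to one, and covered all $d>5$ with $d\equiv5\pmod 8$ and $3\nmid d$.

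These methods are obstructed by certain solutions of $\lambda+\mu=1$ in units of $O_K[1/2]$, which give elliptic curves that cannot be told apart from the Frey curve. This happens for $d=5,17,33,41,57,89$, among others (see [12], [24]). We remove this obstruction for every real quadratic field.

## 1. Statement of the results

**Theorem.** *Let $K$ be a real quadratic field.*

1) *If 2 is split or ramified in $K$, then FLT holds asymptotically over $K$.*

2) *If $K=\mathbb Q(\sqrt5)$, then FLT holds over $K$ for every prime $p\ge5$.*

**Corollary 1.** *Let $d\ge2$ be squarefree with $d\not\equiv21\pmod{24}$. Then FLT holds asymptotically over $\mathbb Q(\sqrt d)$. In particular this is so whenever $d$ is prime.*

**Corollary 2.** *The Eichler–Shimura conjecture, as stated in [12], implies asymptotic FLT over every real quadratic field.*

The fields that we cannot treat unconditionally are those of the exceptional set of [10, Th. 1.2], which has density zero and lies in the class $21\bmod24$. We do not compute the bound on $p$ in 1).

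## 2. Principle of the proof

For 2), we apply Hilbert reciprocity to the symbols $(1-\zeta x,1-\zeta^hy)$, where $x^p+y^p=1$ and $\zeta^p=1$. They come from Ross's element of $K_2$ of the Fermat curve [26]. The result is a congruence modulo 4 which excludes the one case left open in [22].

For 1), put $t=-(a/b)^p$. Hypergeometric Frey representations of dimension two are used in [8] and [14]. We use one of dimension three, $\rho_{1/3}(t)$, from a family with good reduction outside 3. Each prime above 2 divides $abc$, so this representation has non-trivial monodromy there, and the monodromy vanishes modulo $p$. Lowering the level gives a cusp form, from a finite list and unramified at 2, with two Satake parameters whose ratio is the norm of the prime modulo $p$. This bounds $p$.

Most of the work is to show that $\rho_{1/3}(t)$ is automorphic. Its reduction modulo 2 has solvable image, and is automorphic by a switch of parameter in the manner of Wiles. We then follow the congruences
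$$\rho_{5/6}\overset{11}{\equiv}\rho_{5/6+1/11}\overset{2}{\equiv}\rho_{1/3+1/11}\overset{11}{\equiv}\rho_{1/3}.$$

## 3. A congruence modulo 4

Let $p\ge5$ be prime and let $s(h,n)$ be the Dedekind sum. For $h\equiv1\pmod3$ prime to $p$, put
$$T(h)=6s(h,3p)-2s(h,p)=\frac1p\sum_{k\bmod p}\cot\pi\Big(\frac kp+\frac13\Big)\cot\pi\Big(\frac{hk}p+\frac13\Big).$$
The second equality follows by sorting the terms of the cotangent formula for $s(h,3p)$ modulo 3. Thus $T$ is a function on $\mathbb F_p^\times$.

**Lemma 1.** *There is an $h$ with $T(h)-T(1)\notin8\mathbb Z_{(2)}$.*

*Proof.* Suppose not. Let $g(z)=\log(\eta(z)^3/\eta(3z))=-3q+\cdots$, which has period 1. Let $\gamma\in\Gamma_0(3)$ have bottom row $(c,d)$ with $c>0$. By Dedekind's formula, $g(\gamma z)-g(z)-\log((cz+d)/i)$ is constant. The constant is $-\pi iT(d)/2$ if $c=3p$ and $d\equiv1\pmod 3$. For odd $m$ and $j\in\mathbb F_p$ put
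$$u_j=\exp\tfrac m2\big(g(\tfrac{z+j}p)-g(z)\big),\qquad u_\infty=\exp\tfrac m2\big(g(pz)-g(z)\big).$$

The translation $z\mapsto z+1$ permutes these functions. The matrix $\sigma=\left(\begin{smallmatrix}1&-1\\3&-2\end{smallmatrix}\right)$, of order 3, permutes them up to constants. If $p\nmid1+3j$, then $\left(\begin{smallmatrix}1&j\\0&p\end{smallmatrix}\right)\sigma=\gamma\left(\begin{smallmatrix}1&j'\\0&p\end{smallmatrix}\right)$, where $\gamma$ has bottom row $(3p,-2-3j')$. For suitable $m$, our supposition therefore gives $u_j\circ\sigma=\kappa u_{j'}$ with $\kappa$ independent of $j$.

The two remaining indices, $-1/3$ and $\infty$, are consecutive in one cycle of $\sigma$. Any other cycle gives $\kappa^3=1$, so after tripling $m$ we have $\kappa=1$. Rescale $u_\infty$ to make one of the two remaining constants 1. Then so is the other, as $\sigma^3=1$.

The translation and $\sigma$ generate $\Gamma_1(3)$, which thus permutes the $u_j$. Hence $u_\infty$ is a modular unit on $\Gamma_1(3)\cap\Gamma_0(p)$. Its expansion, a multiple of $1+\frac{3m}2q+\cdots$, has bounded denominators [27, Th. 3.52]. The square of this series lies in $\mathbb Z[[q]]$, so by Gauss's lemma the series does too. This is absurd. ∎

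**Lemma 2.** *Let $K$ be a quadratic field in which 2 is inert. If $x,y\in K$ are units at 2 and $x^p+y^p=1$, then $xy\equiv1\pmod4$.*

*Proof.* Write $u\equiv[\bar u](1+2e_u)\pmod4$ for a unit $u$ of an unramified extension of $\mathbb Q_2$, with $[\bar u]$ the Teichmüller lift. The Hilbert symbol of two units is $(-1)^{\mathrm{Tr}(e_ue_v)}$.

The residues $\bar x,\bar y$ are the two primitive cube roots of 1 in $\mathbb F_4$, and $\bar x^pe_x+\bar y^pe_y=1$. Suppose $xy\not\equiv1\pmod 4$, that is, $e_x\ne e_y$. Then one of $e_x$, $e_y$ and $e_{-y/x}=1+e_x+e_y$ vanishes. Passing to the solution $(y,x)$ or $(1/x,-y/x)$, we may assume $e_y=0$. Then $e_x\notin\mathbb F_2$.

Consider the symbol $(1-\zeta x,1-\zeta^hy)$ over the totally imaginary algebra $K\otimes\mathbb Q(\zeta)$, with $\zeta=\zeta_p$. Let $v$ be an odd place.

- If $v(x)<0$, then $-\zeta^hy/(\zeta x)$ has residue of odd order, so is a square. The symbol equals $(-\zeta x,\zeta x)=1$.
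- If $v(1-\zeta x)>0$, then $v(y)>0$ and the second entry is a square. The case $v(1-\zeta^hy)>0$ is symmetric.
- Otherwise both entries are units.

So the product of the symbols at the places above 2 is 1.

Put $w(X)=X/(1-X)$, $U=w(\zeta\bar x)$ and $V=w(\zeta^h\bar y)$. We have $e_u^2\equiv(\mathrm{Frob}(u)-u^2)/2u^2\pmod 2$, which equals $U+e_x^2U^2$ and $V$ for the two entries. Let
$$S(h)=\sum_{\zeta^p=1}w(\zeta\bar y)w(\zeta^h\bar y)\in\mathbb F_4.$$
Since $U=1+w(\zeta^{-1}\bar y)$ and $U^2=w(\zeta^2\bar y)$, reciprocity shows that
$$\mathrm{Tr}_{\mathbb F_4/\mathbb F_2}\big(S(-h)+e_x^2S(h/2)\big)$$
is independent of $h$.

Now $w(e^{2\pi i\theta})=-\frac12+\frac i2\cot\pi\theta$. Lifting $S$ to characteristic zero, we find that $(T(h)-T(1))/4$ is 2-integral and reduces to $S(h)-S(1)$. This difference therefore lies in $\mathbb F_2$. As $\mathrm{Tr}\,1=0$ and $\mathrm{Tr}\,e_x^2=1$, the function $S$ is constant, contradicting Lemma 1. ∎

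## 4. Automorphy lifting

Let $F$ be a CM field, $F^+$ its maximal real subfield, $c$ its conjugation, and $\epsilon$ the $\ell$-adic cyclotomic character, of Hodge–Tate weight $-1$. Coefficients lie in the integers $\mathcal O$ of a large $\ell$-adic field, with residue field $\mathbb F$.

An $n$-dimensional representation $\rho$ of $G_F$, unramified almost everywhere, is *polarized* if $\rho^c\cong\rho^\vee\epsilon^{1-n}$. It is *automorphic* if it comes from a regular algebraic conjugate self-dual cusp form on $GL_n$. A *base change* is a solvable CM extension, linearly disjoint from the fields cut out by the residual representations in play. Finitely many of its completions can be prescribed [7, Lemma 4.1.2], and it does not affect automorphy [1, Lemma 2.2.2].

At $v\nmid\ell$ we use the reduced $\mathcal O$-flat lifting ring, of pure dimension $1+n^2$. At $v\mid\ell$ we use the semistable lifting ring with given regular weights, of pure dimension $1+n^2+[F_v:\mathbb Q_\ell]\binom n2$ [21]. A point with pure Weil–Deligne representation lies on a unique component [3, §3.3]. This applies to automorphic points [5].

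Write $\rho_v\sim\rho'_v$ if, over some finite extension of $F_v$, both are residually trivial and lie on a common component. *Potentially diagonalizable* has the meaning of [1, §1.4]; triangular potentially crystalline representations have this property. For $n=3$, call $\rho_v$ *Steinberg* if its monodromy operator satisfies $N^2\ne0$, the character $\epsilon^3\det\rho_v$ has finite order, and the weights are $0,1,2$ when $v\mid\ell$.

**Lemma 3.** *We have $\rho_v\sim\rho_v'$ if both are Steinberg, or if $v\nmid\ell$ and both are potentially unramified.*

*Proof.* The second case is clear. In the first, over a finite extension both are triangular with diagonal $1,\epsilon^{-1},\epsilon^{-2}$; for $v\mid\ell$ this follows from weak admissibility. Such a representation is given by two cocycles in $\overline{\mathbb Q}_\ell(1)$ and a cochain bounding their cup product. As $H^2(F_v,\mathbb Q_\ell(2))=0$, interpolating the cocycles linearly gives a family, polynomial in a variable $s$, which joins $\rho_v$ at $s=0$ to $\rho_v'$ at $s=1$. Its members are semistable. On a small open subgroup it is defined over the domain $\mathcal O[[\ell s]]$ and is residually trivial. ∎

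Call a subgroup $G_0\subset GL_n(\mathbb F)$ *adequate* if its elements of order prime to $\ell$ generate it and span $M_n(\mathbb F)$, and $H^1(G_0,M_n(\mathbb F))=0$. We use the following condition.

**(A)** $F$ contains $\zeta_\ell$, and contains $i$ if $\ell=2$. The image of $\bar\rho$ has an adequate normal subgroup $G_0$, which is the whole image if $\ell\mid n$.

The next statement is Thorne's theorem [30, Th. 5.1] with two changes: we allow semistable components, and the image may have a quotient of order $\ell$. We go through the proof.

**Proposition 1.** *Let $n$ be odd and $F/F^+$ unramified at finite places. Let $\rho$ be automorphic, semistable above $\ell$, and satisfy (A). Let $S$ be a finite set of places of $F^+$, split in $F$, containing the places above $\ell$, those where $\rho$ ramifies, and at least one more. Let $R$ classify the polarized deformations of $\bar\rho$ that are unramified outside $S$ and lie on the component of $\rho_v$ for $v\in S$. Then $R$ is finite over $\mathcal O$, and its $\overline{\mathbb Q}_\ell$-points are automorphic.*

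*Proof.* Put $d=[F^+:\mathbb Q]$. As $n$ is odd, a polarized lift extends to a homomorphism from $G_{F^+}$ to the group $\mathcal G_n$ of [7], uniquely up to scaling the pairing. The ring of such homomorphisms, framed at $S$, is thus a power series ring over $R$ in $n^2(|S|+1)$ variables. Let $\mathrm{ad}$ be the residual adjoint representation of $G_{F^+}$.

*Auxiliary places.* Put $F_m=F(\zeta_{\ell^m})$. An auxiliary datum is a place $v\notin S$, split in $F_m$, together with an idempotent $e$ of one of two kinds:

- $\bar\rho(\mathrm{Frob}_v)$ is semisimple and $e$ is one of its eigenprojectors, as in [29], [30];
- $e=1$, with no condition on Frobenius.

At $v$ we allow direct sums of an unramified lift of $\ker e$ and a lift of $\mathrm{im}\,e$ with scalar inertia. This condition has tangent space of dimension $h^0(F_v,\mathrm{ad})+1$. Its annihilator consists of the unramified classes $\phi$ with $\mathrm{tr}(e\,\phi(\mathrm{Frob}_v))=0$.

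Let $\phi$ be a dual Selmer class which is non-zero over $F_m$. We show that some datum excludes it. Let $\tilde F/F_m$ be the field cut out by $\bar\rho$. Suppose first that $\phi(G_{\tilde F})\ne0$. By the spanning property, some $\sigma\in G_0$ of order prime to $\ell$ has an eigenprojector $e$ with $\mathrm{tr}(e\,\phi(G_{\tilde F}))\ne0$. Then $\mathrm{tr}(e\phi)$ is non-zero on some lift of $\sigma$ to $G_{F_m}$, and Chebotarev's theorem applies. Suppose instead that $\phi(G_{\tilde F})=0$. As $H^1(G_0,M_n)=0$, the class $\phi|_{G_F}$ is a scalar-valued homomorphism trivial on $G_0$. By (A) we then have $\ell\nmid n$, and $e=1$ works.

*Numerology.* The classes trivial over $F_m$ are homomorphisms $\mathrm{Gal}(F_m/F^+)\to\mathbb F$. We impose no condition at the real places, so dual Selmer classes are trivial there. When $\ell=2$ this forces such a homomorphism to vanish on $c$, because an invertible symmetric matrix of odd size is not alternating. So for all $\ell$ these classes span a space of dimension at most $1=h^0(\mathrm{ad}(1))$.

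Choose sets $Q_m$ of data, of fixed size $r$, that exclude all other classes. Each real place has $h^1-h^0=-\binom n2$. By the Greenberg–Wiles formula, the framed ring of level $Q_m$ is generated over the completed tensor product of the full local rings at $S$ by $n^2+r-d\binom n2$ elements. It is thus a quotient of a fixed ring $R_\infty$ of pure dimension $1+n^2(|S|+1)+r$.

*Patching.* Take forms on the definite unitary group, with Iwahori level above $\ell$ and sufficiently small level at the other places of $S$. Their Galois representations are semistable above $\ell$ [5]. Let $\Delta_m$ be the product over $Q_m$ of the $\ell$-parts of the multiplicative groups of the residue fields. The localized spaces of level $Q_m$ are free over $\mathcal O[\Delta_m]$, their coinvariants are the original space, and $\Delta_m$ acts compatibly with inertia. For data of the first kind this is proved in [29, §§5–6] and [30, §4]. For the second kind, the level at $v$ is the kernel of the determinant to that $\ell$-part. The forms are then twists of unramified ones at $v$, and the assertions are immediate.

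Patching gives a finite $R_\infty$-module $M_\infty$ which is free over a power series ring of dimension $\dim R_\infty$. Its support is therefore a union of components. It contains the point $\rho$, hence the unique component through $\rho$. Specializing, we see that $\operatorname{Spec}R$ lies in the support of the original space of forms. ∎

By base change, under (A), automorphy passes from $\rho$ to any congruent polarized $\rho'$ with $\rho_v\sim\rho'_v$ for all $v$.

The next proof follows the methods of Harris and of Khare and Wintenberger, as in [1]. Given a $c$-stable set $\mathcal D$ of places above $\ell$, call the weights *spread* if they are $-2,1,4$ at $\mathcal D$ and $0,1,2$ at the other places above $\ell$.

**Proposition 2.** *Let $\ell\ne3$, and let $\rho,\rho'$ be congruent polarized three-dimensional representations satisfying (A). Suppose both are potentially diagonalizable at $\mathcal D$, and $\rho_v\sim\rho'_v$ at all other finite places. Suppose $\rho$ has weights $0,1,2$, and $\rho'$ has weights $0,1,2$ or spread weights. If $\rho'$ is automorphic, so is $\rho$.*

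*Proof.* 1) Suppose $\rho'$ has spread weights. After base change, at $\mathcal D$ both representations lie on components of sums of crystalline characters.

Choose a cyclic cubic CM extension $F'/F$, split above $\ell$ and linearly disjoint from the field cut out by $\bar\rho$. There are algebraic characters $\varphi$ of $G_{F'}$ with $\varphi\varphi^c=\epsilon^{-2}$ and any weights compatible with this relation. By twisting, we can give them a common reduction, of large prime order and with distinct conjugates under $\mathrm{Gal}(F'/F)$. Inducing two such characters gives congruent representations $\theta,\theta'$ such that:

- $\theta_v\sim\rho_v$ and $\theta'_v\sim\rho'_v$ at $\mathcal D$;
- $\theta_v\sim\theta'_v$ elsewhere, with weights $-2,1,4$ at the remaining places above $\ell$.

Then $\rho\otimes\theta'\epsilon^{-2}$ and $\rho'\otimes\theta\epsilon^{-2}$ are polarized, regular, congruent, and related by $\sim$ everywhere. The image $\Theta$ of $\bar\theta$ is irreducible of order prime to $\ell$, and its field is disjoint from that of $\bar\rho$. So $G_0\otimes\Theta$ is an adequate normal subgroup of the residual image. The second tensor product is automorphic, hence so is the first by Proposition 1. By [1, Lemmas 2.2.2 and 2.2.4], so is $\rho$. The argument is symmetric in $\rho$ and $\rho'$.

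2) Suppose $\rho'$ has weights $0,1,2$. After base change, let $R_2$ classify the polarized deformations of determinant $\det\rho'$ which lie on the component of $\epsilon^2\oplus\epsilon^{-1}\oplus\epsilon^{-4}$ at $\mathcal D$, and on that of $\rho'_v$ elsewhere. By 1), applied twice, it suffices to find a $\overline{\mathbb Q}_\ell$-point of $R_2$.

The induced representations in 1) depend only on the local components. Tensoring therefore gives a map $R\to R_2$, where $R$ is the ring of Proposition 1 for the automorphic tensor product formed from $\rho'$. Over $R_2/\mathfrak m_RR_2$ the universal deformation factors through a finite group, so this ring is finite. Hence $R_2$ is finite over $\mathcal O$.

As $\ell\ne3$, the module $\mathrm{ad}^0$ is self-dual and $H^0(\mathrm{ad}^0(1))=0$. The Böckle–Kisin presentation (see [20, §4] and [3, §4]), framed at $S$ and at the $d$ real places, gives
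$$\dim R_2\ge\dim R^{\rm loc}-8(|S|+d).$$
Here $R^{\rm loc}$ is the completed tensor product of the local rings with fixed determinant. At a real place the local ring classifies symmetric matrices of given determinant, so is smooth of relative dimension 5. Thus $\dim R^{\rm loc}=1+8|S|+3d+5d$ and $\dim R_2\ge1$. ∎

**Lemma 4.** *Let $\ell=2$, and let $\rho_1$ be automorphic of dimension 3. Suppose $\bar\rho_1$ is absolutely irreducible and its image has an element with distinct eigenvalues. Suppose $\rho_1$ is Steinberg above 2 and at a $c$-stable finite set $\Sigma$. Let $\mathcal D$ be the set of places above 2 outside $\Sigma$. After base change, $\bar\rho_1$ has an automorphic lift with spread weights which is Steinberg at $\Sigma$, potentially diagonalizable at $\mathcal D$, and potentially unramified elsewhere.*

*Proof.* We argue as Skinner and Wiles do [28]. After base change, $F/F^+$ is unramified at finite places, the cusp form has Iwahori-fixed vectors, its ramified places are split, and the odd ones have norm $\equiv1\pmod4$. Transfer it to a definite unitary group which is a division algebra exactly at $\Sigma$ ([23], [7, §3.3]).

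Take maximal compact level at $\Sigma$ and Iwahori level at the other ramified places. Take sufficiently small level at one further split place where residual Frobenius has distinct eigenvalues; every lift has $N=0$ there. The space of forms is then exact in the coefficient module, and our form is ordinary at $\mathcal D$.

Change the coefficients in two ways. At the odd Iwahori places, use three distinct characters of order dividing 4. At $\mathcal D$, use the highest weight $(2,0,-2)$, twisted by the finite character of the Iwahori subgroup that cancels its reduction on the torus. The $\mathcal D$-ordinary forms over $\mathbb F$ are unchanged, by Hida's independence of weight [13, §2].

So there is a congruent $\mathcal D$-ordinary eigenform with the new coefficients. It is Steinberg at $\Sigma$ and a principal series at the odd Iwahori places. At $\mathcal D$ its Galois representation is ordinary with weight gaps 3, hence triangular and potentially crystalline. ∎

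## 5. The representations $\rho_\beta(t)$

Let $\beta=(\beta_1,\beta_2,\beta_3)$ consist of non-zero elements of $\mathbb Q/\mathbb Z$, with common denominator $M>2$. On the surface
$$X_t:\quad x_1x_2x_3=t,\qquad x_i\ne0,1,$$
let $\mathcal L$ be the Kummer sheaf of $\prod(1-x_i)^{\beta_i}$. The groups $H^2_c(X_t,\mathcal L)$ form Katz's hypergeometric sheaf $\mathcal H_\beta$. For $t\ne0,1$ in a totally real field $K$, its fibre is a representation $\rho_\beta(t)$ of $G_{K(\zeta_M)}$. We abbreviate $\beta=(b,b,b)$ to $b$, and use the following facts.

**(H1)** [19, §§8.4, 8.17] The sheaf is lisse of rank 3, tame and pure of weight 2 on $\mathbb P^1-\{0,1,\infty\}$ over $\mathbb Z[\zeta_M,1/M\ell]$. Its monodromy is regular unipotent at 0, and regular with exponents $\beta_i$ at $\infty$. At 1 it is a non-trivial pseudo-reflection with exponent $-\sum\beta_i$, whose invariants are the stalk at 1. At a place prime to $M\ell$ where $t$ meets one of these points to order $m$, inertia acts through the $m$-th power of that monodromy.

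**(H2)** If $\beta-\beta'$ has $\ell$-power order, the semisimplified reductions of $\mathcal H_\beta$ and $\mathcal H_{\beta'}$ agree, since those of the Kummer sheaves do.

**(H3)** Poincaré duality polarizes $\rho_\beta(t)$. The weights are $0,1,2$, by Schmid's theorem applied to the monodromy at 0. As $\ell$ varies we get a pure regular compatible system, which is potentially automorphic [25, Th. A]. By solvable descent and [5], its Frobenius-semisimple Weil–Deligne representation at any place $v$ is pure and independent of $\ell$, even for $v\mid\ell$.

In the next lemma, "close enough" depends only on $\beta$ and on the completion at $v$.

**Lemma 5.** *Let $v$ be a finite place, possibly dividing $M$.*

1) *If $t$ is close enough to 0, then $\rho_\beta(t)$ is Steinberg at $v$. The same holds for $\rho_b(t)$ near $\infty$.*

2) *If $3b\ne0$ and $t$ is close enough to 1, then $\rho_b(t)$ has $N=0$ at $v$, and is potentially diagonalizable if $v\mid\ell$.*

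*Proof.* Let $s$ be the local coordinate, and let $V_s$ be the fibre at the tangential base point $s$. By Puiseux's theorem, for each $m$ the fibre at a small enough $s$ is congruent to $V_s$ modulo $\ell^m$. If $v\nmid\ell$ it is even isomorphic to $V_s$. Indeed the monodromy is pro-$\ell$ on a Kummer cover of a small punctured disc, and Galois covers of a punctured disc of $\ell$-power degree are geometrically Kummer [4, §6.3].

1) Take $v\nmid\ell$. The monodromy operator of $V_s$ is $N'+v(s)N_0$, where $N_0$ is regular nilpotent and $N'$ is a nilpotent commuting with it. It is regular for all but one value of $v(s)$. Now use (H3).

2) The monodromy at 1 is finite. So there are finitely many $V_s$, each the sum of a character and $H^2_c(X_1,\mathcal L)$, all pure of weight 2. By Greene's finite-field form of Dixon's theorem [15, Th. 4.37], the Frobenius traces on $H^2_c(X_1,\mathcal L)$ over $\mathbb Q(\zeta_{2M})$ are sums of two products of Jacobi sums. So $V_s$ is potentially triangular, with diagonal entries coming from Hecke characters of weight 2. Taking $v\nmid\ell$, we get $N=0$ and finitely many inertial types.

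Now let $v\mid\ell$, and let $t$ tend to 1 with $V_s$ fixed. By (H3), the $\rho_b(t)$ are eventually points of one potentially crystalline lifting ring, and they converge to $V_s$. Hence $V_s$ is a point of this ring, and it is potentially diagonalizable. The generic fibre of the ring is regular [21], so points near $V_s$ lie on the same component. ∎

**Lemma 6.** *Let $b$ have order 33 or 66. If $t$ and $1-t$ are units at $v\mid11$, then $\rho_b(t)$ has $N=0$ at $v$.*

*Proof.* Take $\ell\ne11$. The function $f=\prod(1-x_i)$ has three critical points on $X_t$, given by $x_1=x_2=x_3=\tau$ with $\tau^3=t$. They are distinct modulo $v$. Put $x_i=\tau e^{u_i}$ with $\sum u_i=0$. The quadratic term of $\log f$ is $-\frac{\tau}{2(1-\tau)^2}\sum u_i^2$, which is non-degenerate modulo $v$.

Let $B_\tau$ be the closed polydisc $|u_i|\le|\zeta_{11}-1|^{11/2}$. Over a finite extension, the cover $y^M=f$ has good reduction above $B_\tau$. The reduction is a union of surfaces $z^{11}-z=Q(w_1,w_2)$, with $Q$ a non-degenerate quadratic form. By comparison with the special fibre [18], the map $H^2_c(B_\tau,\mathcal L)\to H^2(B_\tau,\mathcal L)$ is an isomorphism of potentially unramified lines.

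The three polydiscs are disjoint open subspaces of the adic space of $X_t$. So the sum of the three isomorphisms factors through $H^2_c(X_t,\mathcal L)$. This space has dimension 3, hence is potentially unramified. ∎

**Lemma 7.** *Let $p$ be large, and let $W$ be the ring of integers of a finite unramified extension of $\mathbb Q_p$ containing $\zeta_3$. If $t=x^p$ with $0\ne x\in pW$, then the reduction modulo $p$ of $\rho_{1/3}(t)$ over $W[1/p]$ is Fontaine–Laffaille with weights $0,1,2$.*

*Proof.* Take the closure of the family $X_t$ in $(\mathbb P^1)^3$ over $W[t,1/(1-t)]$, and normalize it in the cover $y^3=f$. Étale locally, the result is one of the following: the product of the $t$-line with a smooth surface or a cyclic quotient singularity; $x_1x_2=t$; or $x_1x_2=tw^3$. The usual toric resolutions, small in the last case, make it proper and semistable.

By [9, Ths. 2.6′ and 6.2], its relative $H^2$ modulo $p$, and so the reduction of $\mathcal H_{1/3}$, comes from a filtered Frobenius module with logarithmic connection. Pull back by $t=x^p$. Since $dt/t=p\,dx/x=0$, the connection has no pole at $x=0$. The pull-back is therefore a non-logarithmic module, and its fibre at a $W$-point is a Fontaine–Laffaille module with the same Hodge numbers. ∎

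## 6. The reduction modulo 2

From now on $K$ is real quadratic, and $\bar\rho(t)$ is the reduction modulo 2 of $\rho_{1/3}(t)$.

The monodromies of $\mathcal H_{1/3}$ at 0 and $\infty$ differ by a pseudo-reflection and have no common eigenvalue modulo 2. So the reduction of $\mathcal H_{1/3}$ is geometrically irreducible. Its projective geometric image $\Gamma$ is a quotient of the triangle group of type $(4,2,4)$, which is $\mathbb Z[i]\rtimes\mu_4$. By Clifford's theorem the abelian image $A$ of $\mathbb Z[i]$ is still irreducible, so it has order 9. Thus
$$\Gamma=A\rtimes\mu_4,\qquad A=\mathbb Z[i]/3 .$$

Put $D=t(t-1)^2$. Let $\mathcal E$ be the curve $y^2=x^3-Dx$, and let $\tau=x^2/D$. The point $P=(t(t-1),D)$ satisfies $\tau(P)=t$. Geometrically, the $\Gamma$-cover is $\tau\circ[3]:\mathcal E\to\mathbb P^1$. Its quotient by $\mu_4$ is the map $L$ with $\tau(3Q)=L(\tau(Q))$, namely
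$$L(z)=z\left(\frac{z^2+6z-3}{3z^2-6z-1}\right)^4 .$$

The arithmetic monodromy normalizes $\Gamma$ and permutes its nine Sylow 2-subgroups. These are self-normalizing, so the resulting cover has no automorphisms and is $L$ over $\mathbb Q(\zeta_3)$. The group $A$ is its own centralizer in $PGL_3$, so it has 2-power index in the normalizer of $\Gamma$.

Let $k$ be the completed maximal unramified extension of $\mathbb Q_3(\sqrt{-3})$, and fix an embedding $K\subset k$. Note that $L(k)$ is stable under inversion.

**Lemma 8.** *Suppose $t$ and $1-t$ are units of $k$.*

1) *They do not both lie in $L(k)$.*

2) *If $t\notin L(k)$, then wild inertia at this place acts absolutely irreducibly on $\bar\rho(t)$, with projective image $A$. Moreover $G_k$ acts irreducibly on $A$.*

*Proof.* 1) The map $L$ reduces to $z^9$, and for a unit $z$ we have
$$L(z)\equiv z^9+3z^7(z-1)^3(z+1)\pmod 9 .$$
If $t=L(z)$ and $1-t=L(w)$, then $z$ and $w$ are units with $z+w\equiv1\pmod{\sqrt{-3}}$. Modulo $3\sqrt{-3}$ we get $z^9+w^9\equiv1-3z^3w^3$, and so
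$$0=L(z)+L(w)-1\equiv-3z^3w^3\big(1+z^4(z+1)+w^4(w+1)\big)\equiv-3z^5w^5 .$$
This is impossible.

2) The curve $\mathcal E$ has good supersingular reduction, and $G_k$ acts irreducibly on $\mathcal E[3]$ through a group of order 4. Consider its affine action on the nine points $Q$ with $3Q=P$. The translations in the image form either the zero subgroup or all of $\mathcal E[3]$. In the first case there is a fixed point, and $t\in L(k)$. So wild inertia is transitive on $L^{-1}(t)$, and its projective image is $A\cong\mathcal E[3]$. ∎

**Lemma 9.** *Let $t$ be as in Lemma 8, 2), and let $\Sigma$ be a finite set of places of $K$ containing those above 6. After a base change over $K(\zeta_{12})$, the representation $\bar\rho(t)$ has an automorphic lift which is Steinberg above $\Sigma$.*

*Proof.* Put $\delta=(\frac14,\frac12,\frac34)$ and $\delta'=\delta+\frac13$. Modulo 3, the sheaf $\mathcal H_\delta$ is geometrically irreducible, with projective local monodromies of orders $3,2,4$. So its projective image is $S_4$, which is self-normalizing in $PGL_3$. The only non-trivial common quotient of $S_4$ and $\Gamma$ has order 2, and the two double covers have different branch points. So the $S_4$-cover stays geometrically irreducible over the $\Gamma$-cover.

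Let $P'=(0,0)-P$. Choose a solvable totally real extension $K_0/K$, linearly disjoint from the field cut out by $\bar\rho(t)$ and $\zeta_{12}$, such that $P'=3Q_v$ is soluble at each place $v$ above $\Sigma$. It is also soluble at each real place. At these places the linear system $|P'+2O|\cong\mathbb P^2$ contains divisors made of three rational points close to $Q_v$.

Hilbert's irreducibility theorem with weak approximation gives a totally real cubic extension $K_1/K_0$, split at these places, and a point $Q\in\mathcal E(K_1)$ close to the $Q_v$. Then $t_1=\tau(P+3Q)$ is close to 0 above $\Sigma$ and at infinity. We can also require that the Galois closure of $K_1/K_0$ keep the linear disjointness, and that the $S_4$-cover have irreducible fibre at $t_1$ over $F=K_1(\zeta_{12})$.

Write $t_1=4s(1-s)$; then $s$ is totally real. Clausen's formula gives
$${}_3F_2\big(\tfrac14,\tfrac12,\tfrac34;1,1;4s(1-s)\big)={}_2F_1\big(\tfrac14,\tfrac34;1;s\big)^2 .$$
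So over $F(s)$, the representation $\rho_\delta(t_1)$ is a finite-order twist of $\mathrm{Sym}^2H^1$ of the curve $y^2=x^3+2x^2+sx$. The projective image of the 3-torsion of this curve over $F(s)$ contains $A_4$, so the curve is modular [11, Th. 3]. By the Gelbart–Jacquet lift and descent, $\rho_\delta(t_1)$ is automorphic.

Its image modulo 3 is adequate. Indeed $M_3$ is a projective module for $S_4$, and the signed permutation matrices of 2-power order span it. By (H1) and Lemma 5, at each place $\rho_\delta(t_1)$ and $\rho_{\delta'}(t_1)$ are both Steinberg or both potentially unramified. By (H2), Lemma 3 and Proposition 1 with $\ell=3$, the representation $\rho_{\delta'}(t_1)$ is automorphic.

Its reduction modulo 2 is $\bar\rho(t_1)$. The projective local system becomes constant after pull-back by $Q\mapsto\tau(P+3Q)$, so $\bar\rho(t)\cong\bar\rho(t_1)\otimes\chi$ for some character $\chi$. By Lemma 8, 2), the projective image has no quotient of order 3. So $\bar\rho(t)$ has no non-trivial self-twist, and $\chi\chi^c=1$. It remains to twist by the Teichmüller lift of $\chi$. ∎

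## 7. Automorphy of $\rho_{1/3}(t)$

We use the theorem of Bartlett, Le Hung and Levin [2, Th. 1.1] at the prime 11: *every three-dimensional potentially crystalline representation of an 11-adic field with weights $0,1,2$ is potentially diagonalizable.*

**Proposition 3.** *There is a constant $C_K$ with the following property. Let $t\in K-\{0,1\}$. Suppose that $t$ and $1-t$ are units above 33, that $t\notin L(k)$, and that at each place above 2 one of $t$, $1/t$, $1-t$ has valuation at least $C_K$. Then $\rho_{1/3}(t)$ is automorphic.*

*Proof.* Let $\Sigma$ be the set of places where $t$ is not a unit. Put
$$b_1=\tfrac56,\qquad b_2=\tfrac56+\tfrac1{11},\qquad b_3=\tfrac13+\tfrac1{11}.$$
By Lemma 8, (H2) and (H3), wild inertia at the chosen place above 3 acts irreducibly on $\rho_{1/3}(t)$, on each $\rho_{b_i}(t)$, and on their reductions modulo any $\ell\ne3$.

*Local behaviour.* We first check that $N=0$ at every place above 3, including a second such place where wild inertia may act reducibly. Let $b\in\{\frac13,b_1,b_2,b_3\}$ and take $\ell\neq3$. We use the argument of Lemma 6 with a single polydisc. Put $x_i=\tau(1+u_i)$ for $i=1,2$, with $\tau^3=t$. Then
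$$f=1-t-\tau\sum_{i=1}^3\frac{x_i}\tau+\tau^2\sum_{i=1}^3\frac\tau{x_i}.$$
Put $u_1=\xi+\eta$ and $u_2=\xi-\eta$. Then
$$f-(1-\tau)^3=-\tau(1-\tau)(3\xi^2+\eta^2)+(4\tau-2\tau^2)\xi^3+\cdots,$$
where the omitted terms lie in the ideal $(\xi\eta^2,\eta^4,\xi^4)$. As $\tau$ and $1-\tau$ are units, we can eliminate the terms involving $\eta$ and write $f/f(0)=g(\xi)+\eta'^2$, with $g=1+3\alpha\xi^2+\cdots$ an integral series and $\alpha$ a unit.

Choose $\xi_0$ with $|\xi_0|<1$ for which the Taylor coefficients $g_j$ of $g/g(\xi_0)$ at $\xi_0$ satisfy $g_1^3=27g_3$, if such a point exists. If it does not, move the centre along the diagonal $x_1=x_2$. The condition is algebraic along this diagonal, and it is best expressed globally, as follows.

Put $x_1x_2=u^2$ and $x_1+x_2=2u+\eta''^2$. This gives local coordinates, and
$$f=\big((1-u)^2-\eta''^2\big)(1-t/u^2).$$
The residual critical point is $u=\tau$, $\eta''=0$. On its open residue polydisc, after a change of the second coordinate, $f$ is the product of $h(u)=(1-u)^2(u^2-t)/u^2$ and $1+\eta'^2$.

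The branch points $0,1,\pm\sqrt t,\infty$ of $y^3=h(u)$ are distinct modulo $v$, and $h$ is not a cube modulo $v$. By Raynaud's theorem on covers of $p$-power degree with equidistant branch locus [31], this curve of genus 3 has tree-like stable reduction. Its components of positive genus lie over the only zero $u=\tau$ of $d\log h$ modulo $v$. So disjoint affinoids with good reduction in that residue disc carry three dimensions of cohomology of the Kummer sheaf of $h$, on which the map $H^1_c\to H^1$ is injective. In the variable $\eta'$, the disc of radius $|\zeta_3-1|^{3/2}$ carries one such dimension, as in Lemma 6.

The prime-to-3 part of $\mathcal L$ is geometrically constant on the residue polydisc. So the product affinoids give a potentially unramified map $H^2_c\to H^2$ of rank 3, which factors through $H^2_c(X_t,\mathcal L)$. Hence $N=0$ above 3.

With (H1) and Lemmas 5 and 6, we conclude that for large $C_K$ each $\rho_{b_i}(t)$ is Steinberg at $\Sigma$ and has $N=0$ elsewhere. Its 2-adic member is potentially diagonalizable at the places above 2 outside $\Sigma$. By [2], its 11-adic member is potentially diagonalizable above 11.

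*Condition (A).* Modulo 11, the subgroup generated by the elements of order prime to 11 is irreducible. It is adequate by the appendix to [29], as $11\ge2(3+1)$.

Modulo 2 the image lies in $GU_3(32)$, because $2^5\equiv-1\pmod{33}$. By Hartley's classification [17], it is solvable or contains $SU_3(32)$. In the solvable case it has an irreducible normal subgroup of odd order, which is adequate. This is the Fitting subgroup or, if the image is monomial, a subgroup of index at most 2.

The group $SU_3(32)$ contains an irreducible subgroup of order 27, which has no invariants in $\mathrm{ad}^0$. By [17], it is generated by the odd-order monomial subgroups containing this subgroup. A cocycle in $\mathrm{ad}^0$ normalized to vanish on the subgroup of order 27 vanishes on each of them. So $SU_3(32)$ is adequate.

*The chain.* Lemmas 9 and 4 give an automorphic lift of $\bar\rho(t)$ with spread weights. By Lemma 3 and Proposition 2 with $\ell=2$, it follows that $\rho_{b_1}(t)$ is automorphic. Over $K(\zeta_{132})$, Proposition 2 with $\ell=11$ gives the automorphy of $\rho_{b_2}(t)$. With $\ell=2$ it then gives that of $\rho_{b_3}(t)$.

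Finally let $\rho$ be the 11-adic member of $\rho_{1/3}(t)$. Make a base change, not containing $\zeta_{11}$, over which $\bar\rho$ is unramified where $t$ meets 1 and all bad places are split. By [1, Th. 4.3.1], $\bar\rho$ has a polarized lift $\rho''$ which lies on the components of $\rho$ at $\Sigma$ and above 33, and is unramified elsewhere. After adjoining $\zeta_{132}$, Proposition 2 compares $\rho''$ with $\rho_{b_3}(t)$. So $\rho''$ is automorphic, and by [1, Th. 4.2.1] so is $\rho$. ∎

## 8. Proofs of the announced results

### 8.1. The theorem

1) Suppose 2 is not inert in $K$, and let $(a,b,c)$ be a solution with $abc\ne0$ and $p$ large. Scale it to generate a prime $\mathfrak m\nmid66$ from a fixed finite set. The primes above 2 have residue field $\mathbb F_2$, so each of them divides $abc$.

By [12, Th. 9] (see also [10, §2]), the Frey curve has the same $p$-torsion as an elliptic curve $E'$ from a finite set. This curve has full 2-torsion and good reduction outside $2\mathfrak m$. If $\mathfrak q\nmid2\mathfrak m$ divides $abc$, then
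$$a_{\mathfrak q}(E')\equiv\pm(\mathrm N\mathfrak q+1)\pmod p .$$
For large $p$, Hasse's bound excludes $\mathfrak q\mid33$. As $a_{\mathfrak q}(E')$ is even, it also excludes $\mathrm N\mathfrak q=p$. So after permuting $a,b,c$, the product $bc$ is prime to $p$, and either $a$ is prime to $p$, or $p$ is inert and divides $a$.

The numbers $-(b/a)^p$ and $-(c/a)^p$ have sum 1. By Lemma 8, after exchanging $b$ and $c$ if necessary, $t=-(a/b)^p$ is not in $L(k)$. Proposition 3 then applies to $t$.

Let $F=K(\zeta_3)$. Let $\rho$ be the $p$-adic member of $\rho_{1/3}(t)$, twisted by the cubic Kummer character of $b^{\pm p}$ that cancels the scalar monodromy at $\infty$. It is polarized and automorphic. By Lemma 8, $\bar\rho$ is absolutely irreducible on $G_{F(\zeta_p)}$.

The valuations of $t$ and $1-t$ are multiples of $p$. By (H1), inertia outside $3\mathfrak mp$ acts through $p$-th powers of unipotent matrices. So $\bar\rho$ is unramified outside $3\mathfrak mp$, and in particular at a prime $\mathfrak P\mid2$ of $F$. On the other hand $\rho$ has $N\ne0$ at $\mathfrak P$. So $\bar\rho(\mathrm{Frob}_{\mathfrak P})$ has two eigenvalues with ratio $\mathrm N\mathfrak P=4$.

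If $a$ is prime to $p$, then $\rho$ is Fontaine–Laffaille above $p$. Otherwise $\rho$ is Steinberg, hence ordinary, at all places above $p$. In that case these places are split in $F/K$, and $\bar\rho$ has crystalline lifts there with weights $0,1,2$, by Lemma 7 and [7, §2.4.1].

By [3, §5.2], $\bar\rho$ has a polarized lift which is unramified outside $3\mathfrak mp$ and crystalline above $p$ with weights $0,1,2$. By [1, Th. 4.2.1], this lift comes from a cusp form $\pi$ on $GL_3$ over $F$, unramified outside $3\mathfrak m$.

At $3\mathfrak m$, the Swan conductor of $\pi$ equals that of $\bar\rho$. By (H3), it also equals that of the reduction modulo 2 of the system containing $\rho$. The latter has image of bounded order, so the conductor of $\pi$ is bounded in terms of $K$. Its infinitesimal character is fixed, so $\pi$ lies in a finite set independent of $p$.

Let $\alpha_1,\alpha_2,\alpha_3$ be the Frobenius eigenvalues attached to $\pi$ at $\mathfrak P$. As $\pi_{\mathfrak P}$ is unramified and generic, the algebraic number
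$$\prod_{i\ne j}(\alpha_i-4\alpha_j)$$
is non-zero. It is divisible by a prime above $p$, so $p$ is bounded.

2) Let $K=\mathbb Q(\sqrt5)$. The exponents 5 and 7 are covered by [16, Th. 5.1]. For $p\ge11$, Kraus shows that the Frey curve of a normalized solution has conductor exponent 3 at 2 [22, §7.1]. By the proof of his Lemma 3, this forces $abc$ to be odd and $c_4=16(c^{2p}-a^pb^p)$ to have valuation 5 at 2. But Lemma 2, with $x=-a/c$ and $y=-b/c$, gives $ab\equiv c^2\pmod4$. So that valuation is at least 6, a contradiction. ∎

### 8.2. Corollaries 1 and 2

The theorem leaves only the case $d\equiv5\pmod8$, $d>5$. If $3\nmid d$, asymptotic FLT holds by [10, Th. 1.2], which gives Corollary 1. Under the Eichler–Shimura conjecture it holds for all these $d$ by [12, Th. 2], which gives Corollary 2. ∎
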